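\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{The Duffin--Schaeffer Problem on Manifolds of Large Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cM$ be an $l$--nondegenerate analytic submanifold of $\R^n$, where $n$ is large in terms of $l$ only. For an arbitrary function $\psi\ge0$, almost no or almost every point of $\cM$ is shown to be simultaneously $\psi$--approximable according as $\sum\psi(q)^n$ converges or diverges. An asymptotic formula for the number of solutions is obtained, and the target may move freely. This proves the Duffin--Schaeffer conjecture for these manifolds, whose dimension may be as small as $n^{o(1)}$. It also determines the measure on $\cM$ of the limsup and liminf sets attached to any set of denominators.
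\end{abstract}

\section{Introduction and statement of the result}

Let $n\ge2$ be an integer and let $\|x\|$ be the distance from $x\in\R^n$ to $\Z^n$ in the supremum norm. Given $\tau>1$ and $\cQ\subset\N$, consider the sets
\[
W_{\tau,n}(\cQ):=\left\{x\in\R^n:\|qx\|<q^{1-\tau}\text{ for infinitely many }q\in\cQ\right\}
\]
and $W^*_{\tau,n}(\cQ):=W_{\tau,n}(\cQ)\setminus W_{\tau,n}(\N\setminus\cQ)$. The Hausdorff dimension of the first was found by Borosh and Fraenkel~\cite{BF}. That of the second was found by Adiceam~\cite{Ad} for $\tau>2+1/n$. He identified the overlaps between the neighbourhoods of rationals with different denominators as the main obstacle, and related it to the Duffin--Schaeffer conjecture. Indeed, to restrict the denominators is to work with an approximating function $\psi$ which is not monotonic. In the whole space the Lebesgue theory for such functions is now known, by the theorems of Gallagher~\cite{Ga}, of Pollington and Vaughan~\cite{PV} and of Koukoulopoulos and Maynard~\cite{KoM}.

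The same problem is studied here on a submanifold $\cM\subset\R^n$. Recall that $\cM$ is \emph{$l$--nondegenerate} at a point if the partial derivatives of orders $1$ to $l$ of a local parametrisation span $\R^n$ there. For monotonic $\psi$, Khintchine's theorem holds on nondegenerate manifolds: see~\cite{BDV,VV} for planar curves and~\cite{Be,BY,BD} in general. These proofs rely on averaging over all denominators of a given size.

Without monotonicity, the convergence case was obtained under rank conditions on the second derivatives (see~\cite{BVVZ,Si} and the references there) and for the parabola~\cite{Hu}. The general question is raised again in~\cite{CSTY}. The divergence case requires control of the overlaps. Huang~\cite{Hu} asks whether the divergence of $\sum(\varphi(q)\psi(q)/q)^n$, where $\varphi$ is Euler's function, forces almost every point of $\cM$ to be $\psi$--approximable. He calls this the Duffin--Schaeffer conjecture for manifolds and reports no progress on it in the literature.

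The main result of this paper settles both cases, without the factor $\varphi(q)/q$, as soon as $n$ is large in terms of the order of nondegeneracy.

\begin{thm}\label{main}
For every $l\ge1$ there is an integer $n_0(l)$ with the following property. Let $n\ge n_0(l)$ and let $\cM$ be an analytic submanifold of $\R^n$ which is $l$--nondegenerate at almost every point. Let $\psi:\N\to[0,1/2]$ be any function and $(\theta_q)_{q\ge1}$ any sequence in $\R^n$. Set
\[
R(x,Q):=\#\{q\le Q:\|qx-\theta_q\|<\psi(q)\},\qquad \Psi(Q):=\sum_{q\le Q}(2\psi(q))^n .
\]
If $\Psi$ is bounded, then $R(x,\cdot)$ is bounded for almost every $x\in\cM$. Otherwise, for almost every $x\in\cM$,
\[
R(x,Q)\sim\Psi(Q)\qquad(Q\to\infty).
\]
\end{thm}

Nothing is assumed about the rank of the second fundamental form, and the dimension $d$ of $\cM$ may be of order $n^{1/l}$. For large $n$ the theorem thus applies to every manifold which is parametrised by real polynomials of degree at most $l$ and lies in no hyperplane. This includes the affine Veronese and Segre varieties and the Grassmannians of $l$--planes in Pl\"ucker coordinates. For any fixed $\delta>0$ and large $n$, it also applies to a generic analytic germ of dimension $d\ge n^{\delta}$.

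Taking $\psi(q)=\min(q^{1-\tau},1/2)$ on $\cQ$, or on its complement, and $\psi(q)=0$ elsewhere gives the following.

\begin{coro}
Let $\cM$ be as in Theorem~\ref{main}, let $\cQ\subset\N$ and let $\tau>1$. Then $W_{\tau,n}(\cQ)$ has zero or full measure in $\cM$ according as $\sum_{q\in\cQ}q^{n(1-\tau)}$ converges or diverges. The liminf set $W^*_{\tau,n}(\cQ)$ has full measure in $\cM$ if this series diverges while $\sum_{q\notin\cQ}q^{n(1-\tau)}$ converges, and it has zero measure otherwise.
\end{coro}

The theorem does not cover curves, for which $l\ge n$, and it says nothing about Hausdorff dimension. The origin of the constraint on $n$ is discussed at the end of Section~2.

In the proof, the counting function is expanded into waves, one for each primitive vector $h\in\Z^n$, which are constant on the hyperplanes orthogonal to $h$. Two waves are almost orthogonal on $\cM$ unless the corresponding hyperplane sections of $\cM$ are tangent to high order. The main point is that such tangencies are rare (Proposition~\ref{few}). The idea of first discarding a small part of the manifold by quantitative non--divergence is taken from the monotonic theory~\cite{BY,SST}. The counting of cubes in Section~2.2 is that of Szemer\'edi's cube lemma, and the passage from a variance bound to an asymptotic formula is classical.

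\paragraph{Notation}
\begin{itemize}
\item $|\cdot|$: the supremum norm of a vector, or the largest modulus of a coefficient of a polynomial.
\item $\lambda$: Lebesgue measure. Also $e(y):=e^{2\pi iy}$, and $\|G\|_2$ is the norm in $L^2(\R/\Z)$.
\item $M:=l+4$ and $c:=2^{-M-3}/l$.
\item $K$ is large in terms of $l$. Then $\eps>0$ is small in terms of $l$ and $K$. Finally $n$ is large in terms of $l$ and $\eps$; in particular $\eps n\ge1$.
\item $H$ is a power of $2$, and $A:=H^{\eps n}\ge H$.
\item A term $O(1)$ \emph{in an exponent} is bounded in terms of $l$ alone. The constants implied by $\ll$, $\gg$ and $\asymp$, and the meaning of ``$H$ large'', may depend on $n$, on the manifold and on the set $\cK$ introduced below.
\end{itemize}

\section{Auxiliary lemmas}

Theorem~\ref{main} is a local statement. After permuting the coordinates, one may therefore assume that $\cM=f(U)$, where $U\subset\R^d$ is an open ball and
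\[
f(t)=(t,f_{d+1}(t),\dots,f_n(t))
\]
is analytic and $l$--nondegenerate on a neighbourhood of $\overline U$. For $h\in\R^n$ put $u_h:=h\cdot f$.

Let $\cR$ be the quotient of $\R[x_1,\dots,x_d]$ by the ideal generated by the monomials of degree $l+1$. Let $J_th\in\cR$ be the Taylor polynomial of $x\mapsto u_h(t+x)-u_h(t)$. Nondegeneracy means that
\begin{equation}\label{jet}
|J_th|\asymp|h|\qquad(t\in U,\ h\in\R^n).
\end{equation}
In particular $n<\binom{d+l}{l}$, so that $d>M$ for large $n$.

\subsection{On the gradients of integer linear forms}

\begin{lem}\label{dioph}
For almost every $t\in U$, one has $\inf_{h\in\Z^n\setminus\{0\}}|h|^{\eps n}|\nabla u_h(t)|>0$.
\end{lem}

\begin{proof}
Two results of Kleinbock and Margulis are used. A function $F$ is $(C,\alpha)$--good on an open set if, for every ball $B$ in that set and every $\delta>0$, the inequality $|F|<\delta\sup_B|F|$ holds on at most a proportion $C\delta^\alpha$ of $B$.
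\begin{itemize}
\item[a)] Given finitely many analytic functions, every point has a neighbourhood on which all their linear combinations, and all maxima of moduli of such combinations, are $(C,\alpha)$--good for some $C,\alpha>0$ \cite[Lemma~3.1 and Proposition~3.4]{KM}.
\item[b)] Let $B$ be a ball and $g:3^nB\to\mathrm{GL}_n(\R)$ a continuous map. Suppose that, for every wedge product $w$ of linearly independent integer vectors, $|g(\cdot)w|$ is $(C,\alpha)$--good on $3^nB$ and $\sup_B|g(\cdot)w|\ge1/n$. Then, for $\delta\le1/n$, the lattice $g(t)\Z^n$ has a non--zero vector of norm less than $\delta$ for at most a proportion $O_{n,d,C,\alpha}(\delta^\alpha)$ of the points $t\in B$ \cite[Theorem~5.2]{KM}.
\end{itemize}

Let $B$ be a small ball about a point of $U$. For a subspace $V\subset\R^n$ of dimension $j\ge1$, let $r(V)$ be the largest rank of the maps $V\ni h\mapsto\nabla u_h(t)$, $t\in B$. Near a point where this rank is attained, the functions $u_h$ with $h\in V$ depend on only $r(V)$ suitable coordinates. Hence $j<\binom{r(V)+l}{l}$ by~\eqref{jet}. Thus $r(V)\ge1$ and, as $n$ is large, $r(V)\ge3/\eps$ whenever $j>\eps n/3$. In all cases
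\[
r(V)\ge r_j:=\lceil 3j/(\eps n)\rceil .
\]

Define $g_H(t)h:=H^{-2}\left(A\nabla u_h(t),h_{d+1},\dots,h_n\right)$. By~a), applied to the minors of $g_1$, the goodness hypothesis of~b) holds for $g_H$ uniformly in $H$. Let $w$ be a decomposable $j$--vector of norm one. Since $r(V)\ge r_j$ for the subspace $V$ it represents, some coordinate of $g_1(t)w$ involving at least $r_j$ of the first $d$ basis vectors does not vanish identically on $B$. By compactness of the Grassmannian,
\[
\sup_B|g_H(\cdot)w|\gg A^{r_j}H^{-2j}\ge H^j
\]
uniformly in $w$. So~b) applies for large $H$.

If $H/2<|h|\le H$ and $|\nabla u_h(t)|\le|h|^{-\eps n}$, then $|g_H(t)h|\ll1/H$. Such an integer vector $h$ therefore exists only on a subset of $B$ of measure $\ll H^{-\alpha}$. The Borel--Cantelli lemma completes the proof, since each $\nabla u_h$ with $h\ne0$ vanishes only on a null set.
\end{proof}

It is thus enough to prove Theorem~\ref{main} for almost every point of $f(\cK)$, where $\cK\subset U$ is a compact set on which
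\begin{equation}\label{K}
|\nabla u_h(t)|\gg|h|^{-\eps n}\qquad(h\in\Z^n\setminus\{0\}).
\end{equation}
Such a set is fixed from now on, together with a small constant $c_1>0$ depending on it.

\begin{lem}\label{spacing}
\begin{itemize}
\item[i)] Let $t\in\cK$ and let $E\subset\R^d$ be a subspace of dimension $j$. The number of $h\in\Z^n$ such that $|h|\le2H$ and $\nabla u_h(t)$ lies within $A^{-2}$ of $E$ is $\ll A^{2j}$.
\item[ii)] Let $t$ lie within $c_1A^{-2}$ of $\cK$ and let $g>0$. The number of $h\in\Z^n$ with $0<|h|\le H$ and $|\nabla u_h(t)|\le g$ is
\[
\ll\min\left(H^{n-d}(1+g)^d,\ H^ng^{1/\eps}\right).
\]
\end{itemize}
\end{lem}

\begin{proof}
The gradients in~i) have norm $\ll H\le A$ and, by~\eqref{K}, are $\gg1/A$ apart. This proves~i).

In~ii), the last $n-d$ coordinates of $h$ determine the first $d$ to within $g$, which gives the first bound. The second derivatives of $u_h$ are $\ll|h|$, so~\eqref{K} still holds at $t$ for $|h|\le2H$. The vectors being counted, together with $0$, are therefore $\gg g^{-1/(\eps n)}$ apart. This gives the second bound.
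\end{proof}

\subsection{Steps to a count of tangencies}

\begin{defi}
Let $t\in\cK$ and let $h,h'\in\Z^n$ be linearly independent, with $|h|,|h'|\le H$. The pair $(h,h')$ is \emph{aligned} at $t$ if $\nabla u_{h'}(t)$ lies within $A^{-2}$ of the line $\R\nabla u_h(t)$. It is \emph{tangent} at $t$ if
\[
|J_th'-w\,J_th|\le A^{-K}\qquad\text{for some }w\in\cR .
\]
\end{defi}

Tangency says that the level sets of $u_h$ and $u_{h'}$ through $t$ almost agree to order $l$. Comparing linear terms shows that a tangent pair is aligned. By Lemma~\ref{spacing},
\begin{equation}\label{partners}
\text{for each $h$ there are $\ll A^2$ vectors $h'$ such that $(h,h')$ is aligned at $t$.}
\end{equation}
This allows slightly more than $H^n$ tangent pairs, whereas a bound well below $H^n$ is needed. The multiplier $w$ depends on the pair, so tangency is not a linear condition. The next lemma shows that it becomes linear along cubes.

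\begin{lem}\label{algebra}
Let $X_0,\dots,X_M$ be distinct variables among $x_1,\dots,x_d$ and let $v_0,\dots,v_M\in\cR$. For $I\subset\{1,\dots,M\}$ write $X_I=\sum_{i\in I}X_i$ and $v_I=\sum_{i\in I}v_i$. If $X_0+X_I$ divides $v_0+v_I$ for every $I$, then there is $w\in\cR$ such that $v_i=wX_i$ for $1\le i\le M$.
\end{lem}

\begin{proof}
The divisors are homogeneous, so the $v_i$ may be regarded as polynomials of degree at most $l$, with divisibility in the usual sense. All indices below lie in $\{1,\dots,M\}$.

Let $1\le\#I\le3$ and $k\notin I$. The hypothesis for $\{k\}$ and for $I\cup\{k\}$ shows that $v_I$ vanishes where $X_I=X_0+X_k=0$. The restriction of $v_I$ to $\{X_I=0\}$ thus vanishes on at least $M-3>l$ distinct hyperplanes. It is therefore zero, that is,
\begin{equation}\label{three}
X_I\mid v_I\qquad(1\le\#I\le3).
\end{equation}

Write $v_i=X_ib_i$. By~\eqref{three} for $I=\{i,j\}$, one has $b_i=b_j$ on $\{X_i+X_j=0\}$. A monomial containing neither $X_i$ nor $X_j$ thus has the same coefficient in $b_i$ and in $b_j$. Define $w$ by giving each monomial of degree less than $l$ its coefficient in $b_i$, for any $i$ such that $X_i$ does not occur in it. After replacing $v_i$ by $v_i-wX_i$, property~\eqref{three} still holds and $X_i^2\mid v_i$. It remains to prove that now $v_i=0$.

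Suppose that $v_i=X_i^kc_i$ for all $i$, where $k\ge2$. Let $I=\{i,j,j'\}$ have three elements, and let a bar mean that the three corresponding variables are set to zero. The part of $v_I$ of degree $k$ in these variables is
\[
X_i^k\bar c_i+X_j^k\bar c_j+X_{j'}^k\bar c_{j'},
\]
and it is divisible by $X_I$. Since $X_i^k$, $X_j^k$ and $(X_i+X_j)^k$ are linearly independent, $\bar c_i=0$. Every monomial of $c_i$ thus contains $X_i$, $X_j$ or $X_{j'}$. One can choose $j$ and $j'$ so that the last two do not occur in it, so it contains $X_i$. Hence $X_i^{k+1}\mid v_i$ for all $i$, and the lemma follows by induction on $k$.
\end{proof}

\begin{prop}\label{few}
If $H$ is large and $t\in\cK$, at most $H^{(1-c)n}$ pairs are tangent at $t$.
\end{prop}

\begin{proof}
Assume the contrary. Put $\eta:=A^{-K}$, write $J$ for $J_t$, and evaluate all gradients at $t$. Write $a\approx b$ if $|a-b|\le A^{O(1)}\eta$. The idea is to find a set of tangent pairs for which the ratio of the two gradients is almost constant, and then to prove that this ratio is almost a rational number of small height.

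Multipliers $w$ may always be taken of degree less than $l$. For such $w$ and for $h\in\Z^n$ with $0<|h|\le2H$,
\begin{equation}\label{division}
|w|\le A^{O(1)}|w\,Jh| .
\end{equation}
Indeed, $|Jh|\ll A$ and the linear part of $Jh$ has norm $\gg1/A$, so the $l$ homogeneous parts of $w$ can be bounded one after the other.

\medskip\noindent\emph{First step: a set with few differences.}
The multiplier of a tangent pair satisfies $|w(0)|\ll A^2$. Sort the pairs according to the value of $w(0)$ to within $\eta$. As $\eps$ is small, one finds a real number $s$ and a set $S$ of at least $H^{(1-2c)n}$ tangent pairs such that
\begin{equation}\label{ratio}
|\nabla u_{h'}-s\nabla u_h|\ll H\eta
\end{equation}
for $(h,h')\in S$. This inequality then also holds on the difference set $S-S$. By~\eqref{K}, an element of $S$, or of $S-S$, is determined by its first component. Both sets thus have $\ll H^n$ elements.

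\medskip\noindent\emph{Second step: many cubes.}
Let $N_k$ be the number of tuples $(z_0,\dots,z_k)$ such that $z_0+\sum_{i\in I}z_i\in S$ for all $I\subset\{1,\dots,k\}$. Here $z_1,\dots,z_k\in S-S$. Two admissible values of $z_0$ for the same $(z_1,\dots,z_k)$ give a tuple counted by $N_{k+1}$. By the Cauchy--Schwarz inequality, $N_{k+1}\gg N_k^2H^{-kn}$. Since $N_0\ge H^{(1-2c)n}$,
\[
N_M\gg H^{(M+1)n-2^{M+1}cn}=H^{(M+1)n-n/(4l)}.
\]
Write $z_i=(h_i,h_i')$. Discard the tuples in which some $\nabla u_{h_i}$ lies within $A^{-2}$ of the span of $\nabla u_{h_0},\dots,\nabla u_{h_{i-1}}$. By Lemma~\ref{spacing} there are $\ll H^{Mn}A^{2M}$ of them, so at least $N_M/2$ tuples remain.

\medskip\noindent\emph{Third step: a common multiplier.}
Consider a remaining tuple. Define an automorphism $\Phi$ of $\cR$ by sending $X_i$ to $Jh_i$ for $0\le i\le M$, and the other variables to orthonormal linear forms orthogonal to all the $\nabla u_{h_i}$. Its linear part and the inverse of that part have norm at most $A^{O(1)}$. The exponent does not depend on $d$, because only $M+1$ of the linear forms fail to be orthonormal. Moreover, $\Phi$ is block triangular with respect to the degree, and its $l+1$ diagonal blocks are symmetric powers of the linear part. Thus $\Phi$ and $\Phi^{-1}$ have norm at most $A^{O(1)}$.

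Put $v_i:=\Phi^{-1}(Jh_i')$. As the elements of $S$ are tangent, each $v_0+v_I$ is within $A^{O(1)}\eta$ of a multiple of $X_0+X_I$. The hypothesis of Lemma~\ref{algebra} is a system of linear equations depending only on $d$ and $l$. The tuple $(v_i)$ is therefore within $A^{O(1)}\eta$ of an exact solution. It follows that there is $w\in\cR$ with
\[
Jh_1'\approx w\,Jh_1\qquad\text{and}\qquad Jh_2'\approx w\,Jh_2 .
\]
By~\eqref{division}, the first relation determines $w$ to within $A^{O(1)}\eta$ and gives $|w|\le A^{O(1)}$. Together with~\eqref{ratio}, it also gives $w(0)\approx s$.

Now fix all the $z_i$ except $z_2$, in such a way that $z_2$ can take as many values as possible. This produces a single $w$ as above and a set $T\subset S-S$ with
\[
\#T\gg H^{n-n/(4l)},\qquad Jh'\approx w\,Jh\quad\text{for all }(h,h')\in T .
\]

\medskip\noindent\emph{Fourth step: a chain.}
Send an element $\big((k_1,k_1'),\dots,(k_l,k_l')\big)$ of $T^l$ to $(k_1'-k_2,\dots,k_{l-1}'-k_l)$. This map takes $\ll H^{(l-1)n}$ values, so it is not injective. The difference of two distinct elements with the same image has the form $\big((g_0,g_1),(g_1,g_2),\dots,(g_{l-1},g_l)\big)$, where the $g_i\in\Z^n$ are not all zero and $|g_i|\le4H$. They satisfy
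\[
Jg_i\approx w^iJg_0\qquad(0\le i\le l).
\]
In particular $g_0\ne0$, by~\eqref{jet}. For a polynomial $P=\sum_{i\le l}p_iY^i$ with $|P|\le A^{O(1)}$, it also follows from~\eqref{jet} that
\begin{equation}\label{dictionary}
\sum_ip_ig_i\approx0\iff P(w)\,Jg_0\approx0 .
\end{equation}

\medskip\noindent\emph{Conclusion.}
Let $P_0:=(Y-w(0))^l$. Neither $w-w(0)$ nor $Jg_0$ has a constant term, so $P_0(w)Jg_0=0$ in $\cR$. By Cramer's rule, any linearly independent family among the $g_i$ satisfies
\begin{equation}\label{cramer}
\Big|\sum_ip_ig_i\Big|\gg H^{-l}\max_i|p_i| .
\end{equation}
As $K$ is large, \eqref{dictionary} shows that $g_0,\dots,g_l$ are linearly dependent. Let $r\in\{1,\dots,l\}$ be least such that $g_r=\sum_{i<r}\beta_ig_i$ for some real numbers $\beta_i$. These are quotients of integers of size $\ll H^l$.

Put $P_1:=Y^r-\sum_{i<r}\beta_iY^i$, so that $P_1(w)Jg_0\approx0$. Euclidean division gives $P_0=P_1P_2+P_3$, with $\deg P_3<r$ and $|P_2|,|P_3|\le A^{O(1)}$. Then $P_3(w)Jg_0\approx0$. Since $g_0,\dots,g_{r-1}$ are independent, \eqref{dictionary} and~\eqref{cramer} give $P_3\approx0$. Every complex root $\zeta$ of $P_1$ is $\ll H^l$, and hence satisfies $(\zeta-w(0))^l=P_3(\zeta)\approx0$.

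The mean of these roots is $\beta_{r-1}/r=a/b$, where $a$ and $b\ne0$ are integers of size $\ll H^l$. Therefore $|s-a/b|\le A^{O(1)}\eta^{1/l}$. For any $(h,h')\in S$, \eqref{ratio} now yields
\[
|\nabla u_{bh'-ah}|\le A^{O(1)-K/l}.
\]
But $h$ and $h'$ are linearly independent, so $bh'-ah$ is a non--zero integer vector of norm $\ll H^{l+1}$. By~\eqref{K}, the left--hand side is $\gg A^{-l-1}$. This is a contradiction when $K$ is large in terms of $l$.
\end{proof}

The constraint on $n$ in Theorem~\ref{main} can now be explained. The saving $H^{-cn}$ in Proposition~\ref{few} has to absorb a bounded power of $A=H^{\eps n}$. This forces $\eps$ to be small, and Lemma~\ref{dioph} then needs many independent tangent directions. The exponents $O(1)$ in this paper are polynomial in $l$, so one may take $\eps=\exp(-O(l))$ and $n_0(l)=\exp(O(l^2))$. On a curve all gradients are parallel and the level sets are points, so a different idea would be required there.

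\section{Proof of the main Theorem}

Let $\cP$ contain one vector from each pair $\pm h$ of primitive vectors of $\Z^n$. Set $\cP_H:=\{h\in\cP:H/2<|h|\le H\}$. Theorem~\ref{main} will be deduced from the following quasi--orthogonality statement.

\begin{prop}\label{bessel}
For $h\in\cP$, let $G_h$ be a trigonometric polynomial on $\R/\Z$ all of whose frequencies $k$ satisfy $|k|\ge|h|^{n/2}$. Assume that only finitely many $G_h$ are non--zero, and that $\|G_h\|_2^2\le m_HH^{-n}$ for $h\in\cP_H$. Then
\[
\int_{\cK}\Big|\sum_{h\in\cP}G_h(u_h(t))\Big|^2dt\ll\sum_Hm_H .
\]
\end{prop}

For each $H$ put $\rho:=c_1A^{-2K}$. Take a maximal $\rho/4$--separated subset of $\cK$, and consider the balls $B$ of radius $\rho$ centred at its points $t_B$. Their total measure is $\ll1$. Choose smooth functions $\chi_B\ge0$ supported in $B$, with derivatives of order $j$ of size $\ll_j\rho^{-j}$, such that $\chi_H:=\sum_B\chi_B$ is at most $1$ everywhere and equals $1$ on $\cK$. It suffices to bound
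\begin{equation}\label{square}
\int\Big|\sum_H\chi_H(t)\sum_{h\in\cP_H}G_h(u_h(t))\Big|^2dt .
\end{equation}

One elementary fact will be used several times. If a partial derivative of $u$ has modulus $\asymp g$ on a cube $C$ of side $\ell$, a change of variable gives
\begin{equation}\label{density}
\int_C|G(u(t))|^2dt\ll\lambda(C)\Big(1+\frac1{g\ell}\Big)\|G\|_2^2 .
\end{equation}

\subsection{The diagonal terms}

Fix $H$, and let $g\ll H$ run through the integer powers of $2$. Tile $\R^d$ by cubes of side a small constant times $g/H$. Suppose that $h\in\cP_H$ and that a cube $C$ contains a point of the support of $\chi_H$ at which $g/2<|\nabla u_h|\le g$. Then $|\nabla u_h|\le2g$ on $C$, and one partial derivative of $u_h$ has modulus $\asymp g$ there. The number of such $h$ for a given $C$ is bounded by Lemma~\ref{spacing}~ii). For $g<1$, use the geometric mean of the two bounds in that lemma. By~\eqref{density},
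\begin{align*}
\sum_{h\in\cP_H}\int\chi_H^2|G_h(u_h)|^2dt
&\ll m_HH^{-n}\bigg(\sum_{1\le g\ll H}H^{n-d}g^d\Big(1+\frac H{g^2}\Big)+\sum_{g<1}H^{n-d/2}g^{1/(2\eps)}\frac H{g^2}\bigg)\\
&\ll m_H,
\end{align*}
since $d\ge3$ and $\eps<1/4$.

\subsection{The off--diagonal terms}

Let $H_1\le H$, and let $h\in\cP_{H_1}$ and $h'\in\cP_H$ be distinct, hence linearly independent. When $H$ is bounded there are boundedly many such pairs, and the Cauchy--Schwarz inequality reduces them to the diagonal terms. Assume therefore that $H$ is large. The quantities $A$ and $\rho$, the balls $B$ and the words ``aligned'' and ``tangent'' all refer to $H$.

\begin{lem}\label{waves}
Let $I_B:=\int\chi_B\chi_{H_1}G_h(u_h)\overline{G_{h'}(u_{h'})}\,dt$. Then $|I_B|\ll\kappa\,\lambda(B)\|G_h\|_2\|G_{h'}\|_2$, where one may take
\[
\kappa=\begin{cases}
A^{5K}&\text{in all cases,}\\
A^{5K}H^{-n/(20l)}&\text{if $(h,h')$ is not tangent at $t_B$,}\\
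H^{-2n}&\text{if $(h,h')$ is not aligned at $t_B$.}
\end{cases}
\]
\end{lem}

\begin{proof}
By~\eqref{K} and~\eqref{density},
\begin{equation}\label{ball}
\int_B|G_{h'}(u_{h'})|^2dt\ll A\rho^{d-1}\|G_{h'}\|_2^2,
\end{equation}
and likewise for $h$. The first bound follows by the Cauchy--Schwarz inequality.

Order the variables so that $|\partial_du_h(t_B)|=|\nabla u_h(t_B)|$. Then $|\partial_du_h|\gg1/A$ on the ball $B^*$ of centre $t_B$ and radius $A^3\rho$. Use $v:=(t_1,\dots,t_{d-1})$ and $y:=u_h(t)$ as coordinates, and let $(v_B,y_B)$ correspond to $t_B$. The image of $B$ lies in a box
\[
\mathcal B=\{|v-v_B|\le\rho,\ |y-y_B|\le CH\rho\},\qquad C\ll1.
\]
The inverse change of variables is defined on $\mathcal B$, with values in $B^*$. Its derivatives of order $j$ are $\ll_jA^{O(j)}$. The same then holds for the function $F(v,y):=u_{h'}(t)$.

Put $\sigma:=H^{-n/10}$, so that $\sigma\le\rho$. By means of a smooth function of $\nabla_vF/\sigma$, split $I_B$ into an integral $I'$ over a region where $|\nabla_vF|\ge\sigma$ and an integral $I''$ over
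\[
\Omega:=\{t\in B:|\nabla_vF|\le2\sigma\}.
\]

In $I'$, fix $y$, expand $G_{h'}$ into its frequencies $k$, and integrate by parts in $v$. The factor $G_h(y)$ is not differentiated. Since $|k|\gg H^{n/2}$, each integration by parts gains a factor
\[
A^{O(1)}\sigma^{-2}|k|^{-1}\le|k|^{-1/2}.
\]
Do this sufficiently many times, then sum over $k$ and integrate over $y$ using the Cauchy--Schwarz inequality. This gives
\[
|I'|\ll H^{-2n}\lambda(B)\|G_h\|_2\|G_{h'}\|_2 .
\]

At a point of $\Omega$ one has $|\nabla u_{h'}-s\nabla u_h|\le2\sigma$, where $s=\partial_du_{h'}/\partial_du_h$ has size $\ll A^2$. With the same $s$, the left--hand side is $\ll A^3\rho$ at $t_B$. So $\Omega$ is empty unless $(h,h')$ is aligned at $t_B$, which proves the third bound.

Finally, assume that $(h,h')$ is not tangent at $t_B$. Modulo multiples of $J_{t_B}h$, the element $J_{t_B}h'$ equals the Taylor polynomial of $F(\cdot,y_B)$ at $v_B$ without its constant term. Some coefficient of this polynomial thus exceeds $A^{-K}$ in modulus. Hence there are a unit vector $\omega\in\R^{d-1}$ and $j\in\{1,\dots,l\}$ such that $|\partial_\omega^jF|\gg A^{-K}$ at $(v_B,y_B)$. This remains true throughout $\mathcal B$, where the derivative varies by at most $A^{O(1)-2K}$.

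If $j=1$, then $\Omega$ is empty. Otherwise apply the standard sublevel set estimate to $\partial_\omega F$, whose derivative of order $j-1$ is bounded below. On each segment of $\mathcal B$ parallel to $\omega$, the image of $\Omega$ then has measure $\ll(A^K\sigma)^{1/l}$. The coordinate $y$ is constant on these segments, so
\[
\int_\Omega|G_h(u_h)|^2dt\ll A\rho^{d-2}(A^K\sigma)^{1/l}\|G_h\|_2^2 .
\]
Together with~\eqref{ball} and the Cauchy--Schwarz inequality, this gives the second bound.
\end{proof}

Fix $B$ and sum $\kappa$ over the distinct $h\in\cP_{H_1}$ and $h'\in\cP_H$. By~\eqref{partners} there are $\ll A^2H_1^n$ aligned pairs. By Proposition~\ref{few}, the number of tangent pairs is
\[
\ll\min\big(A^2H_1^n,H^{(1-c)n}\big)\le A(H_1H)^{n/2}H^{-cn/2}.
\]
As $\eps$ is small, it follows that
\[
(H_1H)^{-n/2}\sum_{h,h'}\kappa\ll H^{-n}+A^{5K+2}\big(H^{-n/(20l)}+H^{-cn/2}\big)\ll H^{-1}.
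\]
Summing over $B$, the off--diagonal terms of~\eqref{square} with $H$ large contribute
\[
\ll\sum_{H_1\le H}H^{-1}\sqrt{m_{H_1}m_H}\le\Big(\sum_H\sqrt{m_H/H}\Big)^2\ll\sum_Hm_H .
\]
This completes the proof of Proposition~\ref{bessel}.

\subsection{Completion of the proof}

Assume first that, for every $q$,
\begin{equation}\label{floor}
\psi(q)=0\qquad\text{or}\qquad\psi(q)\ge q^{-3/(2n)}.
\end{equation}
Fix $\delta\in(0,1)$; implied constants may now depend on it. For each $q$ with $\psi(q)>0$, let $\mathbf 1_q$ be the indicator function of $\{x:\|x-\theta_q\|<\psi(q)\}$. There are trigonometric polynomials $\phi_q^\pm$ on $\R^n/\Z^n$, of degree at most $C/\psi(q)$ in each variable, where $C=C(n,\delta)$, such that
\[
\phi_q^-\le\mathbf 1_q\le\phi_q^+,\qquad\int(\phi_q^+-\phi_q^-)\le\delta\,(2\psi(q))^n .
\]
Indeed, the indicator function of an arc has a majorant $S^+$ and a minorant $S^-$ of degree at most $D$ with $\int(S^+-S^-)=2/(D+1)$. These are Selberg's polynomials~\cite[Chapter~1]{Mo}. Taking one such pair in each coordinate, set
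\[
\phi_q^+:=\prod_iS_i^+,\qquad\phi_q^-:=\phi_q^+-\sum_j(S_j^+-S_j^-)\prod_{i\ne j}S_i^+ .
\]
All Fourier coefficients of $\phi_q^\pm$ are $\ll\psi(q)^n$. Put $\phi_q^\pm:=0$ if $\psi(q)=0$. Changing finitely many values of $\psi$ to zero, one may assume that $C/\psi(q)\le q^{2/n}$ whenever $\psi(q)>0$.

Fix a sign and write $\phi_q$ for $\phi_q^\pm$. Grouping the frequencies by direction gives
\[
E_Q(t):=\sum_{q\le Q}\Big(\phi_q(qf(t))-\int\phi_q\Big)=\sum_{h\in\cP}G_h(u_h(t)),\qquad
G_h(y):=\sum_{a\ne0}\sum_{q\le Q}\widehat{\phi_q}(ah)\,e(aqy).
\]
If $\widehat{\phi_q}(ah)\ne0$ then $|h|\le q^{2/n}$, so the frequencies of $G_h$ are at least $|h|^{n/2}$ in modulus. For $L\ge1$ set
\[
b_L:=L^n\sum_{q\le Q,\ \psi(q)\le2C/L}\psi(q)^{2n}.
\]
Let $h\in\cP_H$. The triangle inequality in $a$ and Parseval's identity in $q$ give
\[
\|G_h\|_2\ll\sum_{a\ge1}(aH)^{-n/2}\,b_{aH}^{1/2}.
\]
Since $n\ge3$, the Cauchy--Schwarz inequality yields $\|G_h\|_2^2\ll H^{-n}\sum_{a\ge1}a^{-n/2}b_{aH}$. For each $a$, summing a geometric series shows that $\sum_Hb_{aH}\ll\Psi(Q)$. Proposition~\ref{bessel} therefore gives
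\begin{equation}\label{variance}
\int_{\cK}|E_Q(t)|^2dt\ll\Psi(Q).
\end{equation}

\subsubsection{The case of convergence}

Suppose that $\Psi$ is bounded. Replacing $\psi(q)$ by $\max(\psi(q),q^{-3/(2n)})$ for large $q$ keeps $\Psi$ bounded, so~\eqref{floor} may be assumed. By~\eqref{variance} for the majorants,
\[
\int_{\cK}R(f(t),Q)\,dt\ll\Psi(Q)+\Psi(Q)^{1/2}\ll1 .
\]
By monotone convergence, $R(f(t),\cdot)$ is bounded for almost every $t\in\cK$.

\subsubsection{The case of divergence}

Suppose that $\Psi$ is unbounded. By the previous case, the integers $q$ with $\psi(q)<q^{-3/(2n)}$ contribute a bounded amount to $R$ almost everywhere. They also contribute a bounded amount to $\Psi$, so~\eqref{floor} may again be assumed.

Let $Q_k$ be the least integer with $\Psi(Q_k)\ge k^2$. Then $\Psi(Q_k)\le k^2+1$. By~\eqref{variance}, the set of $t\in\cK$ with $|E_{Q_k}(t)|>k^{7/4}$ has measure $\ll k^{-3/2}$. Apply the Borel--Cantelli lemma for both signs. For almost every $t\in\cK$, all limit points of $R(f(t),Q_k)/\Psi(Q_k)$ then lie in $[1-\delta,1+\delta]$.

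Both $R$ and $\Psi$ are non--decreasing in $Q$, and $\Psi(Q_{k+1})\sim\Psi(Q_k)$. The same conclusion therefore holds as $Q$ runs through all integers. Letting $\delta$ tend to zero along a sequence completes the proof of Theorem~\ref{main}.\qed

\end{document}
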